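\documentclass{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\title{The sharp threshold in the asymmetric Elekes--R\'onyai theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\ctr}{ctr}
\DeclareMathOperator{\Log}{Log}

\begin{document}
\maketitle

\begin{abstract}
Suppose that the graph of a real polynomial $f(x,y)$ passes through $cn|B|$ points of $A\times B\times C$, where $|A|=|C|=n$. Schwartz, Solymosi and de Zeeuw showed that $f$ is additive or multiplicative if $|B|\ge n^{1/2+\varepsilon}$, and Bays and Zou lowered this to $n^\varepsilon$. We show that $|B|\ge\exp(\kappa(\log n)^{2/3})$ is enough, and that this is best possible apart from the constant $\kappa$. The same threshold holds with more variables. On the way we prove that the maximum number of lines in general position that are $cn$-rich on an $n\times n$ cartesian product is $\exp(\Theta((\log n)^{2/3}))$, closing the gap between two bounds of Murphy. We also prove a very unbalanced form of Purdy's conjecture.
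\end{abstract}

\section{Introduction}

\subsection{Background}
Call a polynomial $f(x,y)$ \emph{additive} if $f=g(k(x)+l(y))$ and \emph{multiplicative} if $f=g(k(x)\,l(y))$, for real polynomials $g,k,l$. Elekes and R\'onyai \cite{ER} proved that, for large $n$, these are the only polynomials of bounded degree whose graph can meet an $n\times n\times n$ cartesian product in $cn^2$ points. Schwartz, Solymosi and de Zeeuw found that one factor may be much smaller than the others.

\begin{theorem}[\cite{SSZ}]\label{thm:SSZ}
Fix $c,\varepsilon>0$ and $d$, and let $n$ be large. Let $A,B,C\subset\R$ with $|A|=|C|=n$ and $|B|=n^{1/2+\varepsilon}$. A polynomial of degree $d$ whose graph has $cn|B|$ points in $A\times B\times C$ is additive or multiplicative.
\end{theorem}

How small can $B$ be? The quantitative estimates of Raz, Sharir and Solymosi \cite{RSS} and of Solymosi and Zahl \cite{SZ} take effect when $|B|$ exceeds $n^{1/2}$. Bays and Zou \cite{BZ} reached $|B|\ge n^\varepsilon$, in any number of variables. They obtain expansion by a factor $n^{\delta}$ with $\delta$ exponentially small in $1/\varepsilon$, a factor that becomes trivial when $\varepsilon$ has order $1/\log\log n$.

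Behind Theorem~\ref{thm:SSZ} is a question about lines. A curve is \emph{$k$-rich} on a set if it passes through at least $k$ of its points. Lines are in \emph{general position} if they have distinct directions and no three share a point. Let $R_c(n)$ be the largest number of lines in general position that can be $cn$-rich on an $n\times n$ cartesian product in $\C^2$. Solymosi conjectured that this number is bounded, and Amirkhanyan, Bush, Croot and Pryby \cite{ABCP} proved that over $\R$ it is $n^{o(1)}$. Murphy \cite{Mu} disproved the conjecture and showed, for $0<c<1$, that
\[
\sqrt{\frac{\log n}{\log\log n}}\ \ll_c\ \log R_c(n)\ \ll_c\ \frac{\log n}{\log\log n}.
\]

\subsection{Results}
We determine how far Theorem~\ref{thm:SSZ} can be pushed.

\begin{theorem}\label{thm:main}
Given $c>0$ and $d$, there are $\kappa$ and $n_0$ such that the following holds for $n>n_0$. Let $A,B,C\subset\R$ be finite sets with
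\[
|A|=|C|=n,\qquad |B|\ge\exp\bigl(\kappa(\log n)^{2/3}\bigr).
\]
If $f\in\R[x,y]$ has degree at most $d$ and its graph has $cn|B|$ points in $A\times B\times C$, then $f$ is additive or multiplicative.
\end{theorem}

The polynomial $xy+y^2$ is neither additive nor multiplicative, so the next result shows that only the constant $\kappa$ can be improved.

\begin{theorem}\label{thm:lower}
Given $0<c<1$, there is $\kappa'>0$ such that for all large $n$ there are $A,B\subset\R$ with $|A|=n$ and $|B|\ge\exp(\kappa'(\log n)^{2/3})$ for which every line $z=bx+b^2$, $b\in B$, is $cn$-rich on $A\times A$.
\end{theorem}

Theorem~\ref{thm:main} is the case $\nu=1$ of the following.

\begin{theorem}\label{thm:many}
Given $c>0$, $d$ and $\nu$, there are $\kappa$ and $n_0$ such that the following holds for $n>n_0$. Let $A,C,B_1,\dots,B_\nu\subset\R$ be finite sets with $|A|=|C|=n$ and all $|B_i|\ge\exp(\kappa(\log n)^{2/3})$, and put $B=B_1\times\dots\times B_\nu$. If $f\in\R[x,y_1,\dots,y_\nu]$ has degree at most $d$ and its graph has $cn|B|$ points in $A\times B\times C$, then for some real polynomials $g,k,l$,
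\begin{equation}\label{eq:forms}
f=g\bigl(k(x)+l(y_1,\dots,y_\nu)\bigr)\quad\text{or}\quad f=g\bigl(k(x)\,l(y_1,\dots,y_\nu)\bigr).
\end{equation}
\end{theorem}

For $\nu=2$ and $|B_i|=n^{1/2+\varepsilon}$, it is shown in \cite{SSZ} that $l$ splits as well. The example $x+(y_1-y_2)^2$ given there shows that this fails for $|B_i|=n^{1/2}$, so no such splitting can be added to Theorem~\ref{thm:many}.

Most of our work goes into the problem on lines.

\begin{theorem}\label{thm:lines}
For fixed $0<c<1$ we have $\log R_c(n)=\Theta_c((\log n)^{2/3})$. The same is true in $\R^2$.
\end{theorem}

The lower bound here follows from Theorem~\ref{thm:lower}, whose lines are in general position. As in Theorem~\ref{thm:SSZ}, the density $c$ is fixed throughout. We do not recover the power savings that \cite{RSS,SZ,BZ} give for larger $B$.

Section~\ref{sec:prelim} collects our tools. Section~\ref{sec:lines} proves the upper bound in Theorem~\ref{thm:lines}, and Section~\ref{sec:poly} proves Theorem~\ref{thm:many}. Section~\ref{sec:apps} contains the application to Purdy's conjecture and the proof of Theorem~\ref{thm:lower}.

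\subsection{Outline of proofs}
Suppose that $m$ lines in general position are rich. We may assume that they are defined over a number field. They give a random walk on $C$ that alternates between affine maps and translations $\tau_j$, and its endpoint encodes a sum $\sum g_j\tau_j$, where the $g_j$ are products of slopes. Each time the $g_j$ move substantially beyond their earlier sizes at the places of the field, a new $\tau_j$ can be recovered from the sum. There are only $n$ endpoints, so this happens at most $N\approx\log n/\log m$ times. On the other hand, in $t$ steps the walk travels about $\sqrt t$ step lengths, unless an $e^{-O(t)}$ fraction of the slopes are close together in height. Comparing the two facts gives $\log m\ll N^2$, that is, $\log m\ll(\log n)^{2/3}$.

For polynomials, the fibres $f(\cdot,b)$ either reduce to lines, as in \cite{ER,SSZ}, or they compose almost freely. In the second case a direct count of rich curves gives a stronger bound.

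Several ingredients have precedents. Entropy of sums of dilates was related to heights by Breuillard and Varj\'u \cite{BV}. Lemma~\ref{lem:disc} is a variant of the discriminant argument used to count and equidistribute points of small height \cite{Bi,LM}. Lemma~\ref{lem:spread} combines a martingale argument in the style of Markov cotype \cite{Ba} with the sampling method of Croot and Sisask \cite{CS}. Section~\ref{sec:poly} uses nearby points, in the spirit of \cite{SZ}. The construction joins Murphy's use of F\o lner sets \cite{Mu} to the number fields with which Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ} disproved the sum-product conjecture. Such fields were brought to the balanced Elekes--R\'onyai problem by Pohoata \cite{Po}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Counting}
We use three standard facts.

\begin{lemma}[Walk Lemma \cite{BR}]\label{lem:walk}
A bipartite multigraph with two parts of size $n$ and $\delta n$ edges has at least $\delta^rn$ walks of length $r$ starting in a given part.
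\end{lemma}

\begin{lemma}[Pattern Lemma \cite{RBG}]\label{lem:pattern}
Given $M$ polynomials of degree at most $D$ in $w$ variables over a field, at most $(MD+1)^w$ subsets of them occur as the set of those vanishing at a point.
\end{lemma}

\begin{lemma}[Schwartz--Zippel]\label{lem:vanish}
A nonzero polynomial of degree at most $D$ vanishes on at most a fraction $D/\min|B_i|$ of $B_1\times\dots\times B_\nu$.
\end{lemma}

\subsection{Algebra}
If $f=p\circ k$ we call $k$ an \emph{inner function} of $f$. We may normalize $k$ to be monic with $k(0)=0$. It is then determined by its degree and the top coefficients of $f$, so it is real if $f$ is. A \emph{special family} is a set
\[
\{p(k(x)+\beta):\beta\in\R\}\quad\text{or}\quad\{p(\beta k(x)):\beta\in\R\},
\]
where $p,k$ are nonconstant real polynomials. Its degree is $\deg(p\circ k)$.

\begin{lemma}[Family Lemma]\label{lem:family}\leavevmode
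\begin{enumerate}
\item[(a)] Two distinct nonconstant polynomials of degree at most $d$ lie together in $O_d(1)$ special families.
\item[(b)] Suppose that $f\in\R[x,y_1,\dots,y_\nu]$ has degree at most $d$ and is not of the form \eqref{eq:forms}. For a special family $\mathcal S$ of degree at most $d$, the set of $b\in\R^\nu$ with $f(\cdot,b)\in\mathcal S$ lies in the zero set of a nonzero polynomial of degree at most $d^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Write the first polynomial as $p\circ k$ with $k$ normalized, in one of at most $d$ ways. A family containing it has the form $\{p\circ\ell\circ k\}$, where $\ell$ runs over all translations or over all maps $x\mapsto\beta(x-x_0)+x_0$ with a fixed $x_0$. The second polynomial leaves at most $d$ choices for $\ell$, none of them the identity, and $\ell$ determines the family.

(b) Let $p=\sum_{i\le e}p_it^i$ with $p_e\neq0$. Extend $1,k,\dots,k^e$ to a basis of the polynomials in $x$ of degree at most $d$, and let $w_i(y)$ be the coordinate of $f$ at $k^i$. In the additive case put $l=(w_{e-1}-p_{e-1})/(ep_e)$. If $f(\cdot,b)=p(k+\beta)$ then $\beta=l(b)$, so a nonzero coefficient in $x$ of $f-p(k+l)$ will do.

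In the multiplicative case let $I=\{i\ge1:p_i\ne0\}$. Replacing $k$ by a power, which can only enlarge $\mathcal S$, we may assume $\gcd I=1$. Put $u_i=w_i/p_i$ for $i\in I$. The polynomials $u_i^j-u_j^i$ and the coefficients of $f-p_0-\sum_Ip_iu_ik^i$ vanish at the points $b$ in question. Suppose that they are all identically zero. No $u_i$ is zero, since otherwise all are and $f$ is constant. Choose integers $a_i$ with $\sum_I ia_i=1$ and put $l=\prod u_i^{a_i}$. Then $l^j=u_j$ for $j\in I$, so $l$ is a polynomial and $f=p(kl)$, a contradiction.
\end{proof}

\subsection{Heights}
Let $K$ be a number field. By a \emph{place} $v$ we mean an embedding of $K$ into $\C$ (an infinite place) or into some $\overline\Q_p$ (a finite place), with the usual absolute value $|\cdot|_v$. Give each place mass $1/[K:\Q]$. We write $\int$ for the weighted sum over all places and $\int_\infty$ for the sum over the infinite ones, which have total mass $1$. For $x\in K^*$ the product formula says that $\int\log|x|_v=0$, and the \emph{height} of $x$ is
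\[
h(x)=\int\log^+|x|_v=\frac12\int\bigl|\log|x|_v\bigr|.
\]
Thus $h(1/x)=h(x)$ and $h(xy)\le h(x)+h(y)$. When an infinite place is fixed we regard $K$ as a subfield of $\C$. Put
\[
G_v(\tau,\tau')=\log^+|\tau|_v+\log^+|\tau'|_v-\log|\tau-\tau'|_v,
\]
which is at least $0$ at finite places and at least $-\log2$ at infinite ones. For $\tau\in\C$ let $\tau^*=\tau/\max(1,|\tau|^2)$.

\begin{lemma}[Discriminant Lemma]\label{lem:disc}
Let $\tau_1,\dots,\tau_M\in K^*$ be distinct and of height at most $\eta$, where $\eta\ge(\log M)/(M-1)$. Let $\Gamma_v$ be the average of $G_v(\tau_i,\tau_j)$ over $i\ne j$, increased by $\eta$ if $v$ is infinite. Then $\Gamma_v\ge0$ and $\int\Gamma_v\le3\eta$. At every infinite place, $\Gamma_v\ge\frac13\bigl|\frac1M\sum\tau_i^*\bigr|^2$.
\end{lemma}
\begin{proof}
The bound on $\int\Gamma_v$ follows from the product formula. Fix an infinite place, and put $\mu=\frac1M\sum\tau_i^*$ and $a=\mu/3$. The vectors $(\tau_i-a,1-\bar a\tau_i)$ have maximum norm $\max(1,|\tau_i|)\,|1-\bar a\tau_i^*|$ and pairwise determinants $(1-|a|^2)(\tau_i-\tau_j)$. By Hadamard's inequality for the homogeneous Vandermonde matrix, the product of these determinants over $i<j$ is at most $M^{M/2}$ times the product of the $(M-1)$th powers of the norms. Taking logarithms,
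\[
\Gamma_v\ge\log(1-|a|^2)-\frac1M\sum\log|1-\bar a\tau_i^*|^2\ge2\operatorname{Re}(\bar a\mu)-3|a|^2=\frac{|\mu|^2}3.\qedhere
\]
\end{proof}

\subsection{Sums of dilates}
In this subsection all implied constants are absolute. Let $T\subset K^*$ be a sufficiently large finite set whose elements have height at most $\eta$, where $\eta\ge|T|^{-1/100}$. The following lemma is the main tool of the paper.

\begin{lemma}[Dilate Lemma]\label{lem:dilate}
Let $g_0=1$ and $g_1,\dots,g_t\in K^*$, and put $h_j=h(g_j/g_{j-1})$. Suppose that $\sum_{j=1}^tg_j\tau_j$ takes at most $n$ values on a set $\Omega\subset T^t$ with $|\Omega|\ge|T|^{t-1/10}$. Put $N=1+5\log n/\log|T|$. Then there is $J\subset\{1,\dots,t\}$ with $|J|\le N$ such that
\begin{enumerate}
\item[(i)] $h(g_i)\ll\eta+\sum_{j\in J,\,j\le i}(\eta+h_j)$ for every $i$;
\item[(ii)] if $t>N$, then $\eta+\sum_{j\in J}(\eta+h_j)\gg1$.
\end{enumerate}
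\end{lemma}

We first study the effect of a single summand. A \emph{box} is a family of reals $r_v\ge1$, almost all equal to $1$. Let $\phi_v(x)=\log^+x$ at finite places and $\phi_v(x)=\frac12\log(1+x^2)$ at infinite places. The \emph{excess} of $g\in K$ over the box is
\[
\ex_r(g)=\int\phi_v(|g|_v/r_v).
\]
Note that $\ex_r(g\lambda)\le\ex_r(g)+h(\lambda)$. A random $\tau\in T$ is \emph{hidden from} a random variable $Y$ if every function of $Y$ equals $\tau$ with probability at most $2|T|^{-1/2}$. All our random variables take finitely many values.

\begin{lemma}\label{lem:one}
There is an absolute constant $E\ge1$ with the following property. Let $r$ be a box, let $g\in K^*$, and let $(\tau,Z)\in T\times K$ be random with $\tau$ hidden from $Z$. Put $S=Z+g\tau$.
\begin{enumerate}
\item[(a)] We have $\E\ex_r(S)-\E\ex_r(Z)\le E(\ex_r(g)+\eta)$.
\item[(b)] If $\tau$ is also hidden from $S$, and $\Pr(|Z|_v>r_v)\le1/10$ for all $v$, then $\ex_r(g)\le E\eta$.
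\end{enumerate}
\end{lemma}
\begin{proof}
Let $M=\lceil|T|^{1/20}\rceil$, so that Lemma~\ref{lem:disc} applies. If $\tau$ is hidden from $Y$, then $M$ copies of $\tau$ that are conditionally independent given $Y$ are distinct, except with probability at most $M^2|T|^{-1/2}\le\min(\eta,1/100)$. At an infinite place let $\mu_v(Y)=\E(\tau^*\mid Y)$. Jensen's inequality and Lemma~\ref{lem:disc} give
\begin{equation}\label{eq:mean}
\int_\infty\E|\mu_v(Y)|^2\le10\eta.
\end{equation}
At an infinite place write $z=Z/r_v$ and $\gamma=g/r_v$. At a finite place we use the same notation for absolute values, so $|\gamma|=|g|_v/r_v$.

(a) At a finite place, passing from $Z$ to $S$ increases $\phi_v$ by at most $\phi_v(|\gamma|)+\log^+|\tau|$. At an infinite place we have
\[
\phi_v(|z+y|)-\phi_v(|z|)\le\min\Bigl\{\log(1+|y|),\ \frac{\operatorname{Re}(\bar zy)+|y|^2/2}{1+|z|^2}\Bigr\}.
\]
If $|\gamma|\ge1$, the first bound shows that the increase is at most $2\phi_v(|\gamma|)+\log^+|\tau|$. If $|\gamma|<1$, apply the second bound to $y=\gamma\tau^*$ and then the first to $y=\gamma(\tau-\tau^*)$, noting that $1+|\tau-\tau^*|\le\max(1,|\tau|^2)$. The expected increase is at most
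\[
\tfrac12|\gamma|\,\E|\mu_v(Z)|+\tfrac12|\gamma|^2+2\E\log^+|\tau|\ \ll\ \phi_v(|\gamma|)+\E|\mu_v(Z)|^2+\E\log^+|\tau|.
\]
Sum over places and use \eqref{eq:mean}.

(b) Finite places with $|\gamma|\le1$ contribute nothing to $\ex_r(g)$. Consider a finite place with $|\gamma|>1$ or an infinite place with $|\gamma|>16$. Take $M$ copies $(\tau_i,Z_i)$ that are conditionally independent given $S$, and let $\mathcal D$ be the event that the $\tau_i$ are distinct. With probability at least $3/4$, the event $\mathcal D$ holds and $|Z_1|_v,|Z_2|_v\le r_v$. Since $g(\tau_1-\tau_2)=Z_2-Z_1$, we then have $G_v(\tau_1,\tau_2)\ge\log|\gamma|$, with a loss of $\log2$ if $v$ is infinite. Hence
\[
\E(1_{\mathcal D}\Gamma_v)\ge\E\bigl(1_{\mathcal D}G_v(\tau_1,\tau_2)\bigr)\ge\tfrac12\log|\gamma|\ge\tfrac14\phi_v(|\gamma|).
\]
By Lemma~\ref{lem:disc}, these places contribute at most $12\eta$.

There remain the infinite places with $|\gamma|\le16$. Those where $|\tau|\notin[1/2,2]$ with probability more than $2/5$ have total mass $O(\eta)$, because $h(\tau)\le\eta$. They contribute $O(\eta)$. At any other, let $u$ be the nearest-point projection of $\C$ onto the disc of radius $33$ about $0$, and put
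\[
Q=\operatorname{Re}\bigl(\overline{\gamma\tau^*}\,(u(z+\gamma\tau)-u(z))\bigr).
\]
Projection onto a convex set is monotone and $\tau^*$ is a positive multiple of $\tau$, so $Q\ge0$. With probability at least $1/2$ we have $|z|\le1$ and $1/2\le|\tau|\le2$, and then $Q\ge|\gamma|^2/4$. Conditioning the first term of $Q$ on $S$ and the second on $Z$ gives
\[
|\gamma|^2/8\le\E Q\le33|\gamma|\bigl(\E|\mu_v(S)|+\E|\mu_v(Z)|\bigr).
\]
So $\phi_v(|\gamma|)\ll\E|\mu_v(S)|^2+\E|\mu_v(Z)|^2$, and \eqref{eq:mean} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dilate}]
Let $(\tau_1,\dots,\tau_t)$ be uniform on $\Omega$. Any function of the other coordinates equals $\tau_j$ with probability at most $|T|^{-9/10}$.

\emph{Choosing $J$.} We process $j=1,\dots,t$ in turn, maintaining a nonrandom box $r$ and a random sum $Z$. Initially $Z=0$ and $r=r^0$, where $r^0_v=1$ at finite places and $r^0_v=\rho:=\max(1,(1000E\eta)^{-1/2})$ at infinite places. If $\ex_r(g_j)\le E\eta$, we skip $j$. Otherwise we put $j$ in $J$, replace $Z$ by $S_j=Z+g_j\tau_j$, and replace each $r_v$ by a minimizer of
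\[
\tfrac1{40}\log x+\E\phi_v(|S_j|_v/x)\quad\text{subject to}\quad x\ge r_v\max(1,|g_j/g_{j-1}|_v).
\]
After step $j$ we have
\begin{equation}\label{eq:inv}
\ex_r(g_j)\le500E\eta,\qquad\Pr(|Z|_v>r_v)\le1/20\ \text{ for all }v.
\end{equation}
Indeed, both hold initially. The constraint on $x$ preserves the first, and the second holds because the right derivative at a minimizer is nonnegative.

\emph{The size of $J$.} Let $j\in J$, and let $\mathcal G$ be the event that $\tau_j$ takes a value whose conditional probability given $S_j$ is at most $|T|^{-1/2}$. Suppose that $\Pr(\mathcal G)\ge1/2$. After conditioning on $\mathcal G$, all hypotheses of Lemma~\ref{lem:one}(b) hold for the box and sum before step $j$. This contradicts $\ex_r(g_j)>E\eta$. So $\Pr(\mathcal G)<1/2$. Outside $\mathcal G$ there are at most $|T|^{1/2}$ candidates for $\tau_j$ given $S_j$, so the conditional entropy satisfies
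\[
H(\tau_j\mid S_j)\le\log2+\tfrac34\log|T|\le\tfrac45\log|T|.
\]
Now reveal the full sum, then the $\tau_j$ with $j\notin J$, and then those with $j\in J$ in decreasing order of $j$. For $j\in J$, the value of $S_j$ is known when $\tau_j$ is revealed. Therefore
\[
(t-\tfrac1{10})\log|T|\le\log n+(t-\tfrac15|J|)\log|T|,
\]
which gives $|J|\le N$.

\emph{The size of the box.} Put $\beta=\int\log(r_v/r_v^0)$. The quantity $\beta/40+\E\ex_r(Z)$ starts at $0$. Compare the minimizer with the smallest admissible $x$, and use Lemma~\ref{lem:one}(a) and the bound $\ex_r(g_j)\le500E\eta+h_j$ for the old box. This shows that a step $j\in J$ increases the quantity by $O(\eta+h_j)$. So after step $i$,
\begin{equation}\label{eq:beta}
\beta\ll\sum_{j\in J,\,j\le i}(\eta+h_j).
\end{equation}
At infinite places $\log^+(\rho x)\le\rho^2\phi_v(x)$, so $h(g_i)\le\beta+\rho^2\ex_r(g_i)$. If $\rho=1$, then (i) follows from \eqref{eq:inv} and \eqref{eq:beta}, and (ii) holds because $\eta\gg1$.

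Suppose that $\rho>1$, so that $h(g_i)\le\beta+1/2$. At a skipped index $j$ we have $\ex_r(g_j)\le\rho^{-2}/1000$. The finite places then contribute at most $1$ to $\int\log(|g_j|_v/r_v)=-\beta-\log\rho$. Jensen's inequality on the infinite places gives
\[
\rho^{-2}/1000\ge\tfrac12\log(1+\rho^{-2}e^{-2\beta-2})\ge\tfrac14\rho^{-2}e^{-2\beta-2},
\]
so $\beta\ge1$. If $t>N$ some index is skipped, and (ii) follows. From the first skipped index on we have $h(g_i)\le2\beta$, which gives (i). Before that index, (i) follows from $h(g_i)\le h_1+\dots+h_i$.
\end{proof}

\section{Proof of the upper bound in Theorem~\ref{thm:lines}}\label{sec:lines}

Let $\cL$ be a set of $m$ lines in general position, each $cn$-rich on $A\times C$, where $|A|=|C|=n$. Implied constants now depend on $c$. We assume that $n$ is large and that $\log m\ge(\log n)^{2/3}$. After discarding at most two lines, each line is the graph of an invertible affine map $s$, with slope $\lambda_s$.

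Consider the $\Q$-algebra generated by $A$, $C$ and the coefficients of the lines. Invert the slopes, the nonzero differences within $A$, within $C$ and between slopes, and the determinants expressing that no three lines are concurrent. The quotient by a maximal ideal is a number field $K$, and the image of the configuration still satisfies our assumptions. So we work over $K$. The \emph{distance} between lines $s,s'$ is $h(\lambda_s/\lambda_{s'})$, and diameters refer to this pseudometric.

\subsection{Constructing translations}

\begin{lemma}\label{lem:tau}
There are $\tau_0\in K^*$ and a set $\cL_1$ of $\gg m$ lines such that, for $s\in\cL_1$, the set $C_s=\{y\in C\cap s(A):y+\lambda_s\tau_0\in C\}$ has size $\gg n$.
\end{lemma}
\begin{proof}
Fix $r$ with $r!\ge2c^{-2r-1}$. Choose $x\in A$ and $s_1,\dots,s_{2r+1}\in\cL$ uniformly and independently. For a permutation $\pi$ of $\{1,3,\dots,2r-1\}$ let
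\[
w_\pi=s_{2r}^{-1}s_{\pi(2r-1)}\cdots s_2^{-1}s_{\pi(1)}.
\]
These maps all have the same slope. Let $E_\pi$ be the event that $w_\pi x\in A$ and $s_{2r+1}w_\pi x\in C$. Its probability $p$ does not depend on $\pi$, and $p\ge c^{2r+1}$ by Lemma~\ref{lem:walk}. By Cauchy--Schwarz, $\Pr(E_\pi\cap E_{\pi'})\ge p^2/2$ for some $\pi\ne\pi'$.

We claim that $\Pr(w_\pi=w_{\pi'})\le3/m$. Let $a=\pi(i)$, where $i$ is the first index at which $\pi$ and $\pi'$ differ. Then $w_\pi=us_aw$ and $w_{\pi'}=u's_aw'w$, where $u,u',w,w'$ do not involve $s_a$, and $w'$ is a nonempty word in distinct letters. So $w'$ is the identity with probability at most $1/m$. If it is not, the equation $s_aw's_a^{-1}=u'^{-1}u$ determines either the slope of $s_a$ or its value at the fixed point of $w'$. At most two lines qualify, which proves the claim.

We can therefore fix $s_1,\dots,s_{2r}$ so that $\tau_0=w_{\pi'}-w_\pi$ is a nonzero constant and $E_\pi\cap E_{\pi'}$ still has probability $\gg1$. On this event $s_{2r+1}w_\pi x\in C_{s_{2r+1}}$, and the lemma follows.
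\end{proof}

\begin{lemma}\label{lem:T}
There are $\eta_0\ge0$, $\omega\in K^*$, a set $T=-T\subset K^*$ of at least $\sqrt m$ elements of height at most $\eta_0$, a set $X\subset C$, and a set $\cL_2$ of $\gg m$ lines, such that:
\begin{enumerate}
\item[(a)] for each $y\in X$ there are $\gg|T|$ elements $\tau\in T$ with $y+\omega\tau\in X$;
\item[(b)] $|A\cap s^{-1}(X)|\gg n$ for each $s\in\cL_2$;
\item[(c)] every subset of $\cL_2$ of diameter less than $\eta_0$ has fewer than $\sqrt m$ lines.
\end{enumerate}
\end{lemma}
\begin{proof}
Repeatedly remove from $\cL_1$ a set of $\lceil\sqrt m\rceil$ lines of least possible diameter. This gives $P_1,\dots,P_q$ with $q\asymp\sqrt m$. Let $\varphi_i$ be the average of the functions $1_{C_s}$ over $s\in P_i$. By Cauchy--Schwarz $\sum_{i,j}\langle\varphi_i,\varphi_j\rangle\gg q^2n$, and the diagonal contributes at most $qn$. So for some $i$ we have $\sum_{j>i}\langle\varphi_i,\varphi_j\rangle\gg qn$.

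Join two points of $C$ if they differ by $\pm\lambda_s\tau_0$ for some $s\in P_i$. Delete vertices of degree less than $\varepsilon|P_i|$, one at a time, and let $X$ be what remains. At most $\varepsilon|P_i|n$ edges are lost, so the sum of $\varphi_i$ outside $X$ is at most $2\varepsilon n$. For a small constant $\varepsilon$ we get $\sum_{j>i}\langle1_X,\varphi_j\rangle\gg qn$. Hence $\gg m$ lines of $\bigcup_{j>i}P_j$ satisfy $|C_s\cap X|\gg n$, and we take these as $\cL_2$. Finally, fix $s_0\in P_i$, put $\omega=\lambda_{s_0}\tau_0$ and $T=\{\pm\lambda_s/\lambda_{s_0}:s\in P_i\}$, and let $\eta_0$ be the diameter of $P_i$.
\end{proof}

From now on $\eta=\max(\eta_0,|T|^{-1/100})$ and $N=1+5\log n/\log|T|$.

\subsection{Constructing the walk}
Let $\varpi$ be the probability measure on $X$ proportional to the degrees in Lemma~\ref{lem:T}(a). Then $\varpi(y)\asymp1/n$. For nonempty $S\subset\cL_2$, an \emph{$S$-round} starting at $y\in X$ has two halves.
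\begin{enumerate}
\item Choose $s,s'\in S$ uniformly and independently, and put $\sigma=s's^{-1}$. If $\sigma y\in X$, accept the move to $\sigma y$ with probability $\min(1,\varpi(\sigma y)/\varpi(y))$. Otherwise stay at $y$.
\item Add $\omega\tau$, where $\tau$ is uniform among the elements of $T$ that keep the point in $X$.
\end{enumerate}
Both halves are reversible with respect to $\varpi$. Put $X_\sigma=X\cap\sigma^{-1}(X)$. By Lemma~\ref{lem:T}(b) and Cauchy--Schwarz,
\begin{equation}\label{eq:accept}
\E|X_\sigma|\ge\E|A\cap s^{-1}(X)\cap s'^{-1}(X)|\gg n.
\end{equation}
So a round started from $\varpi$ accepts its move with probability $\gg1$, uniformly in $S$. For a sequence of rounds put $g_0=1$. Put $g_j=g_{j-1}\lambda_s/\lambda_{s'}$ if round $j$ accepts the move $s's^{-1}$, and $g_j=g_{j-1}$ otherwise.

\begin{lemma}\label{lem:low}
There is a constant $c_1>0$ such that the following holds. Start from $\varpi$ and perform $t\le c_1\log m$ rounds, with any prescribed sets $S_1,\dots,S_t$. With probability at least $1-m^{-1/40}$, the sequence $(g_j)$ satisfies the conclusions of the Dilate Lemma.
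\end{lemma}
\begin{proof}
The \emph{record} of the walk consists of the starting point $y_0$, the pairs $(s,s')$, and the decisions whether to accept. It determines the $g_j$. Let $\Omega\subset T^t$ be the set of sequences $(\tau_j)$ that can occur with a given record. The endpoint lies in $X$ and equals $a+\omega g_t^{-1}\sum g_j\tau_j$, where $a$ depends only on the record. So the sum takes at most $n$ values on $\Omega$. By Lemma~\ref{lem:T}(a), the record has probability at most
\[
\varpi(y_0)\prod_j|S_j|^{-2}\cdot e^{O(t)}\,|\Omega|/|T|^t.
\]
The records with $|\Omega|<|T|^{t-1/10}$ thus have total probability at most $e^{O(t)}m^{-1/20}$.
\end{proof}

Apply this to $\lfloor N\rfloor+1$ rounds with $|S|=1$, which is allowed since $N\ll(\log n)^{1/3}$. All $g_j$ equal $1$, so conclusion (ii) gives $N\eta\gg1$. As $|T|^{1/100}$ is much larger than $N$, it follows that $\eta=\eta_0$.

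\subsection{The walk spreads out}

\begin{lemma}\label{lem:spread}
Suppose that $t\ge1$ consecutive $S$-rounds started from $\varpi$ satisfy $\E h(g_i)\le\Sigma$ for all $i\le t$. Then $S$ has a subset of size at least $e^{-O(t)}|S|$ and diameter $O(\Sigma/\sqrt t)$.
\end{lemma}
\begin{proof}
Let $U=(U_v)$ be a random real vector with finitely many nonzero coordinates. Its \emph{profile} is the family of functions $F_v(a)=\Pr(U_v>a)$. Write $F^w$ for the profile of $U+w$, and put
\[
|F|=\E\int|U_v|,\quad V(F)=\int\!\!\int_\R F_v(1-F_v),\quad\|F-F'\|^2=\int\!\!\int_\R(F_v-F'_v)^2.
\]
Then $V(F^w)=V(F)\le|F|$, and for a random profile $F$,
\begin{equation}\label{eq:var}
V(\E F)=\E V(F)+\E\|F-\E F\|^2.
\end{equation}
Let $\chi(p)=3p^2-2p^3$, and define the \emph{centre} of $F$ by
\[
\ctr(F)_v=\int_\R\bigl(\chi(F_v(a))-1_{a<0}\bigr)\,da.
\]
This is the expected median of three copies of $U_v$, so $\ctr(F^w)=\ctr(F)+w$. Since $|\chi(p)-\chi(p')|\le6|p-p'|(p(1-p)+|p-p'|)$, Cauchy--Schwarz gives
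\begin{equation}\label{eq:ctr}
\int|\ctr(F)_v-\ctr(F')_v|\le6\|F-F'\|\sqrt{V(F)}+6\|F-F'\|^2.
\end{equation}

\emph{A martingale step.} Let $F^i_y$ be the profile of $(\log|g_i|_v)$ for the walk started at $y$. Let $\widetilde F^i_y$ be the average of $F^i_{y'}$ over a second half-round $y\to y'$. If $y\to y^+$ is a first half-round and $w=(\log|g_1|_v)$, then $F_y^{i+1}$ is the average of $(\widetilde F^i_{y^+})^w$. Put $V_i=\E V(F_y^i)$, with $y$ distributed according to $\varpi$. Applying \eqref{eq:var} to both halves, which preserve $\varpi$, we get
\[
V_{i+1}-V_i\ge\E\|F_y^{i+1}-(\widetilde F^i_{y^+})^w\|^2.
\]
As $V_0=0$ and $V_t\le2\Sigma$, the right side is at most $2\Sigma/t$ for some $i<t$. Write $F_y=F_y^{i+1}$ and $F'_y=\widetilde F_y^i$ for this $i$. For $\sigma=s's^{-1}$ put $w_\sigma=(\log|\lambda_s/\lambda_{s'}|_v)$. Since $\varpi\asymp1/n$, we have
\[
\sum_{y\in X}(|F_y|+|F'_y|)\ll n\Sigma,\qquad\E_{s,s'}\sum_{y\in X_\sigma}\|F_y-(F'_{\sigma y})^{w_\sigma}\|^2\ll n\Sigma/t.
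\]
By \eqref{eq:accept} and Markov's inequality, there are $\gg|S|^2$ pairs $(s,s')$ for which $|X_\sigma|\gg n$ and the inner sum is $O(n\Sigma/t)$.

\emph{A sampling step.} Fix such a pair. Let $\bar F$ be the average of $F_y$ over $X_\sigma$, and $\bar F'$ the average of $F'_y$ over $\sigma(X_\sigma)$. Then $V(\bar F),V(\bar F')\ll\Sigma$ and $\|\bar F-(\bar F')^{w_\sigma}\|^2\ll\Sigma/t$. Independently sample $t$ points from $X_\sigma$ and $t$ points from $\sigma(X_\sigma)$, and let $\widehat F$ and $\widehat F'$ be the corresponding sample averages. By \eqref{eq:var}, $\E\|\widehat F-\bar F\|^2\le V(\bar F)/t$, and likewise for $\widehat F'$. Now apply \eqref{eq:ctr} to compare $\bar F$ with both $\widehat F$ and $(\widehat F')^{w_\sigma}$. For at least half of the samples we obtain
\begin{equation}\label{eq:estimate}
\int\bigl|\ctr(\widehat F)_v-\ctr(\widehat F')_v-(w_\sigma)_v\bigr|\ll\Sigma/\sqrt t.
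\end{equation}
These samples make up an $e^{-O(t)}$ fraction of $X^{2t}$. So some single element of $X^{2t}$ satisfies \eqref{eq:estimate} for $e^{-O(t)}|S|^2$ pairs. The two centres depend only on that element. Fixing the most popular $s$, we find $e^{-O(t)}|S|$ lines $s'$ at mutual distance $O(\Sigma/\sqrt t)$.
\end{proof}

\subsection{Completing the proof}
For $a\ge-1$ let $S_a$ be a largest subset of $\cL_2$ of diameter at most $2^a\eta$. Put $\ell_a=\log|S_a|$ and $\delta_a=\ell_a-\ell_{a-1}$. Lemma~\ref{lem:T}(c) gives $\ell_{-1}\le\frac12\log m$, while $S_a=\cL_2$ for large $a$. Hence
\begin{equation}\label{eq:sum}
\log m\ll\sum_{a\ge0}\delta_a\le\log m.
\end{equation}
Fix a large constant $D\ge1/c_1$. Call $a\ge0$ \emph{large} if $\delta_a\ge D$, and \emph{small} otherwise.

\emph{The large indices.} Put $t_a=\lfloor\delta_a/D\rfloor$, and let $\Sigma_a=\max_{i\le t_a}\E h(g_i)$ for $S_a$-rounds started from $\varpi$. If $D$ is large enough, the subset given by Lemma~\ref{lem:spread} is bigger than $S_{a-1}$. Its diameter therefore exceeds $2^{a-1}\eta$, and
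\[
\Sigma_a\gg2^a\eta\sqrt{t_a}.
\]
Now form one walk by performing a block of $t_a$ $S_a$-rounds for each large $a$, in increasing order. Its length is at most $c_1\log m$, so Lemma~\ref{lem:low} applies. Let $J_a$ be the part of $J$ in block $a$, with $J=\emptyset$ on the exceptional event. Each block starts from $\varpi$, and each of its steps has $h_j\le2^a\eta$. Applying conclusion (i) at the start of block $a$ and at a time within it gives
\[
\Sigma_a\ll\eta+\sum_{b\le a}2^b\eta\,\E|J_b|+m^{-1/40}t_a2^a\eta.
\]
Divide by $2^a\eta$ and sum over $a$ to get $\sum\sqrt{t_a}\ll N$. Consequently
\[
\sum_{a\text{ large}}\delta_a\ll\sum t_a\ll N^2.
\]

\emph{The small indices.} Fix a large constant integer $\Delta$. Put $a_0=0$ and $b_k=a_{k-1}+\Delta$, and let $a_k$ be the least index with $\ell_{a_k}\ge\ell_{b_k}+D$. Suppose that this defines $a_1,\dots,a_q$ and then stops. We have $q\le c_1\log m$. The small $\delta_a$ sum to $O(1)$ between consecutive $a_k$, and also after $a_q$. So their total is $O(q+1)$.

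Form a walk of $q$ rounds, using $S_{a_k}$ in round $k$. At most a fraction $e^{-D}$ of $S_{a_k}$ lies within distance $2^{b_k-1}\eta$ of a given line. A move is accepted with probability $\gg1$, so for large $D$ we have $h_k>2^{b_k-1}\eta$ with probability $\gg1$. On the other hand, outside the exceptional event of Lemma~\ref{lem:low}, conclusion (i) shows that every $k\notin J$ satisfies
\[
h_k\le h(g_k)+h(g_{k-1})\ll2^{a_{k-1}}\eta=2^{b_k-\Delta}\eta.
\]
For large $\Delta$ these two bounds are incompatible. So each $k$ lies in $J$ with probability $\gg1$, and $q\ll N$.

Combining the two cases with \eqref{eq:sum} gives
\[
\log m\ll N^2\ll1+(\log n/\log m)^2,
\]
and so $\log m\ll(\log n)^{2/3}$.\qed

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:many}}\label{sec:poly}

Here $A,C\subset\R$ have large size $n$, and a polynomial in $\R[x]$ is \emph{rich} if its graph is $cn$-rich on $A\times C$. Implied constants depend on $c$, $d$ and $\nu$.

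\subsection{Polynomials that do not reduce to lines}

\begin{lemma}\label{lem:free}
Let $\mathcal F$ be a set of $m$ rich polynomials of degree $d\ge2$. Suppose that at most $q$ of them share any nonlinear real inner function. Suppose also that, for each real polynomial $p$, at most $q$ of them have the form $p\circ\ell$ with $\ell$ real and linear. Then $m\le q\exp(O(\sqrt{\log n}))$.
\end{lemma}
\begin{proof}
Let $r=\lceil\sqrt{\log n}\rceil$. A \emph{word} is a tuple $(f_1,\dots,f_{2r})\in\mathcal F^{2r}$. Its \emph{curve} is the set of $(x_0,x_r)\in\C^2$ that extend to a solution of
\[
f_{2i-1}(x_{i-1})=f_{2i}(x_i),\qquad1\le i\le r.
\]
Eliminating $x_1,\dots,x_{r-1}$ by successive resultants gives an equation for the curve. It has degree at most $d^r$ in each of $x_0,x_r$, and degree at most $rd^r$ in the coefficients of the $f_i$. The curve contains no vertical line.

\emph{Few words share a component.} We claim that a given irreducible curve lies in the curves of at most $(2^{O(r)}qm)^r$ words. Let $u$ be an indeterminate. Form a bipartite multigraph on two copies of $\overline{\C(u)}$, with an edge from $\xi$ on the left to $f(\xi)$ on the right for each $f\in\mathcal F$. Keep only the vertices within distance $2r$ of the left vertex $u$. They are nonconstant and have degree at most $dm$ in the graph. A left vertex $\xi$ satisfies $[\C(u,\xi):\C(u)]\le d^r$, and a right vertex $\zeta$ satisfies $[\C(u,\zeta):\C(\zeta)]\le d^r$. Direct the edge between $\xi$ and $\zeta=f(\xi)$ away from $\zeta$ if $\xi\in\C(u,\zeta)$, and away from $\xi$ otherwise. We show that all out-degrees are at most $2^{O(r)}q$.

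If the edge leaves $\xi$, then $f(\xi)=f(\xi')$ for one of the at most $d^r$ conjugates $\xi'\ne\xi$ of $\xi$ over $\C(u)$. The rational functions that agree at $\xi$ and $\xi'$ form a proper subfield of $\C(x)$ containing $f$. By the polynomial form of L\"uroth's theorem, this subfield is $\C(k)$ for a nonlinear polynomial $k$, and its polynomials are the elements of $\C[k]$. When normalized, $k$ is real. So each $\xi'$ accounts for at most $q$ edges.

If the edge leaves $\zeta$, then $\C(\xi)$ is a subfield of $\C(u,\zeta)$ of degree $d$ over $\C(\zeta)$. There are $2^{O(r)}$ such subfields. Indeed, their compositum is generated by $O(r)$ of them, so its Galois closure over $\C(\zeta)$ has a group of order $2^{O(r)}$. This group has $O(r)$ generators, hence $2^{O(r)}$ actions on $d$ points and $2^{O(r)}$ subgroups of index $d$. If $f(\xi)=f'(\xi')=\zeta$ and $\C(\xi)=\C(\xi')$, then $\xi'$ is a M\"obius function of $\xi$, and comparing poles shows that $f=f'\circ\ell$ with $\ell$ complex linear. For fixed $f'$, the slope of $\ell$ has real $d$th power, so it lies in one of $d$ classes modulo $\R^*$. Two polynomials $f$ from the same class differ by a linear substitution with real slope. This substitution is real, since it matches the means of their roots. So each subfield accounts for $O(q)$ edges.

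A directed adjacency matrix with row sums at most $2^{O(r)}q$ and column sums at most $dm$ has norm at most $(2^{O(r)}qm)^{1/2}$. Hence at most $(2^{O(r)}qm)^r$ undirected walks of length $2r$ join two given vertices. If the curve of a word contains the irreducible curve with generic point $(u,\xi)$, then the word labels such a walk from $u$ to $\xi$. This proves the claim.

\emph{Counting rich curves.} Join $x\in A$ to $f(x)$ whenever $f\in\mathcal F$ and $f(x)\in C$. By Lemma~\ref{lem:walk} there are at least $(cm)^{2r}n$ walks of length $2r$ starting in $A$. A word labels at most $d^rn$ of them, so $2^{-O(r)}m^{2r}$ words label $2^{-O(r)}n$ walks each. For each letter of such a word, divide $\R$ into at most $d$ intervals on which it is strictly monotone, and keep the most popular sequence of intervals. We find $2^{-O(r)}n$ points of $A\times A$ on the curve of the word that form a strictly monotone sequence.

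Cut $A$ into blocks of at most $W$ consecutive elements, and thereby cut $A\times A$ into cells. A monotone sequence meets at most $2\lceil n/W\rceil$ cells. So for a suitable $W=2^{O(r)}\le n$, each of these curves has more than $4d^{2r}$ points in some cell. By Lemma~\ref{lem:pattern}, applied with the coefficients of the $f_i$ as variables, the curves of all words cut out at most $2^{O(r^2)}$ different subsets of a cell. Curves that cut out the same subset of more than $4d^{2r}$ points share a component, by B\'ezout's theorem. Each curve has at most $2d^r$ components, so the claim gives
\[
2^{-O(r)}m^{2r}\le n^2\,2^{O(r^2)}(qm)^r.
\]
Thus $m\le qn^{2/r}2^{O(r)}$, as required.
\end{proof}

\subsection{Finding a special family}

\begin{lemma}\label{lem:general}
A set of rich nonconstant polynomials of degree at most $d$, no three of which lie in a special family, has size at most $\exp(O((\log n)^{2/3}))$.
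\end{lemma}
\begin{proof}
We use induction on $d$, for all $c$ at once, so we may assume that all degrees equal $d$. We enlarge sets when necessary to make their sizes equal.

Consider the members $p\circ\ell$ for a fixed real $p$, choosing one $\ell$ for each. The lines $\ell$ are $cn$-rich on $A\times p^{-1}(C)$, and $|p^{-1}(C)|\le dn$. Three parallel or concurrent lines would give three members of a special family. So at least half of the lines are in general position, and Theorem~\ref{thm:lines} bounds their number by $\exp(O((\log n)^{2/3}))$. This settles the case $d=1$.

Next consider the members $\widehat f\circ k$ for a fixed nonlinear real $k$. The polynomials $\widehat f$ have smaller degree and are $(c/d)n$-rich on $k(A)\times C$, and no three lie in a special family. By induction they obey a bound of the same form. Lemma~\ref{lem:free} now applies with $q=\exp(O((\log n)^{2/3}))$.
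\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:many}]
Suppose that $f$ is not of the form \eqref{eq:forms}, and let $M=\min|B_i|$. At least a fraction $c/2$ of the $b\in B$ give a $(c/2)n$-rich polynomial $f(\cdot,b)$. Since $f$ depends on $x$, Lemma~\ref{lem:vanish} shows that only a fraction $O(1/M)$ give a constant. By Lemmas~\ref{lem:family}(b) and~\ref{lem:vanish}, each special family of degree at most $d$ accounts for a fraction $O(1/M)$.

Choose $(c/2)n$-rich nonconstant polynomials $f(\cdot,b)$ greedily, avoiding repetitions and every special family containing two earlier choices. Each earlier choice lies in some special family, so by Lemma~\ref{lem:family}(a) the first $j$ choices exclude a fraction $O(j^2/M)$ of $B$. We thus obtain $\gg\sqrt M$ polynomials, no three in a special family. For large $\kappa$ this contradicts Lemma~\ref{lem:general}.
\end{proof}

\section{Applications and limitations}\label{sec:apps}

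\subsection{Distances between two lines}
Purdy's conjecture, proved in \cite{ER}, says that two $n$-point sets on two lines span a superlinear number of distances unless the lines are parallel or orthogonal. One of the sets can be reduced to $n^{1/2+\varepsilon}$ points by \cite{SSZ}, and to $n^\varepsilon$ points by \cite{BZ}. Lemma~\ref{lem:free} allows fewer still.

\begin{theorem}\label{thm:purdy}
For each $c\ge1$ there is $\kappa$ such that the following holds for large $n$. Let $P_1$ and $P_2$ lie on two lines in $\R^2$, with $|P_1|=n$ and $|P_2|\ge\exp(\kappa\sqrt{\log n})$. If at most $cn$ distances occur between $P_1$ and $P_2$, then the lines are parallel or orthogonal.
\end{theorem}
\begin{proof}
Otherwise, measure positions from the point where the lines meet. The squared distance from $x\in P_1$ to $b\in P_2$ is
\[
f_b(x)=(x-\lambda b)^2+(1-\lambda^2)b^2,\qquad0<|\lambda|<1.
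\]
These quadratics have distinct critical points, so no two share a nonlinear inner function. At most two share a critical value, so at most two have the form $p\circ\ell$ for a given $p$. Apply Lemma~\ref{lem:free} with $q=2$ to $P_1$ and the set of squared distances, both enlarged to size $\lceil cn\rceil$.
\end{proof}

Our threshold in Theorem~\ref{thm:main} is sharp for the class of all polynomials. Theorem~\ref{thm:purdy} shows that it can be lower for particular ones. We do not know whether a bounded number of points on the second line would suffice.

\subsection{The threshold cannot be lowered}
First note that $xy+y^2$ is neither additive nor multiplicative. Otherwise $g$ and $k$ would be linear, and the lines $z=bx+b^2$ would all be parallel or all concurrent. In fact they have distinct slopes, and at most two pass through any point.

We need the following facts. By the Golod--Shafarevich theorem there is a real quadratic field with an infinite, totally real $2$-class field tower (see \cite{Ro}). So for each power of two $D\ge2$ there is a totally real field $K\subset\R$ of degree $D$ and discriminant $\Delta_K\le e^{O(D)}$. For $X,Y\ge1$, such a field has
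\begin{itemize}
\item at most $(2X+1)^D$ integers with all conjugates in $[-X,X]$;
\item at least $Y^{D-1}D^{-1/2}\Delta_K^{-1}$ units $b$ with $\|\Log b\|_\infty\le Y$.
\end{itemize}
Here $\Log b\in\R^D$ lists the values $\log|b|_v$ at the infinite places. These counts are in \cite[Lemmas 3.1, 3.3 and 3.5]{BSSZ}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Put $\varepsilon=(1-c)/4$ and let $D$ be large. Implied constants depend on $\varepsilon$. Let $U$ be the group of positive units of $K$, on which $\Log$ is injective. For a suitable absolute constant $Y$, the set $B_0=\{b\in U:\|\Log b\|_\infty\le Y\}$ has at least $2^{D+1}$ elements.

\emph{An almost invariant set of units.} Put $W=4Y\sqrt D/\varepsilon$. Let $\psi(u)$ be the product of the functions $(1-|u_v|/W)^+$, scaled to have norm $1$ in $L^2(\R^D)$. Its derivative in a direction $w$ has norm $\sqrt3\|w\|_2/W$. Hence for $w=\Log b$ with $b\in B_0$,
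\[
\int_{\R^D}|\psi(u+w)^2-\psi(u)^2|\,du\le2\|\psi(\cdot+w)-\psi\|_2\le2\sqrt3\,Y\sqrt D/W\le\varepsilon.
\]
Consider the sets $F=\{g\in U:\psi(z+\Log g)^2>a\}$. Integrate over $a>0$ and over $z$ in a fundamental domain for $\Log U$ in $\R^D$. The integral of $|F|$ is $1$, and that of $|\{g\in F:bg\notin F\}|$ is at most $\varepsilon$ for each $b\in B_0$. So some nonempty $F$ has the following property. For all $b$ in a set $B\subset B_0$ with $|B|\ge2^D$, at most $2\varepsilon|F|$ elements $g\in F$ have $bg\notin F$. Dividing $F$ by one of its elements, we may assume that $\|\Log g\|_\infty\le2W$ on $F$. In particular $|F|\le\exp(O(D^{3/2}))$.

\emph{An almost invariant set of integers.} Put $Q=e^{2W+Y}$, and let $P_i$ be the set of integers of $K$ with all conjugates in $[-iQ,iQ]$. We have $|P_0|=1$ and $|P_{D^2}|\le\exp(O(D^{3/2}))$. So $|P_{i-1}|\ge(1-\varepsilon)|P_i|$ for some $1\le i\le D^2$. For $b\in B$ and $g\in F$ we have $b/g\in P_1$, and hence $P_{i-1}+b/g\subset P_i$.

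\emph{The set $A$.} For $\theta\in\R\setminus K$, the set
\[
A_\theta=\{g(\theta+p):g\in F,\ p\in P_i\}
\]
has $|F||P_i|\le\exp(O(D^{3/2}))$ elements. The map $x\mapsto bx+b^2$ sends $g(\theta+p)$ to $bg(\theta+p+b/g)$. So for $b\in B$ it sends at least a fraction $1-3\varepsilon$ of $A_\theta$ into $A_\theta$.

Given a large $n$, choose a power of two $D\gg(\log n)^{2/3}$ for which $|A_\theta|\le\varepsilon n$. If $1,\theta_1,\theta_2,\dots$ are linearly independent over $K$, the sets $A_{\theta_j}$ are disjoint. Let $A$ be the union of $\lfloor n/|A_\theta|\rfloor$ of them, with arbitrary points added to reach size $n$. Every line $z=bx+b^2$ with $b\in B$ is then $(1-4\varepsilon)n$-rich on $A\times A$, and $|B|\ge2^D$.
\end{proof}

\end{document}
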